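\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Co}{Co}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\MLR}{MLR}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Curvature Bounds for Wulff Crystals]
{Curvature Bounds for Wulff Crystals\\
in Percolation and the Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

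\begin{abstract}
We consider the Wulff crystal of supercritical Bernoulli percolation,
and of the Ising model at any subcritical temperature. In three
dimensions we show that every cap of height $h$ cut from the crystal has
volume at least $h^{2+o(1)}$. The exponent is optimal, and is that of a
surface of bounded Gaussian curvature. It follows that the crystal falls
away from any facet, in almost every direction, with exponent at least
$3/2$; this is one half of the Pokrovsky--Talapov law. Both facts come
from a quantitative simplex inequality for the surface tension, valid
for all $d\geq 3$. For its proof we show that interfaces of every
orientation have width $n^{o(1)}$ at scale $n$. The same bound holds for
the maximum local roughness of a percolation droplet conditioned to
enclose a large convex set.
\end{abstract}
\maketitle

\section{Introduction}

We consider two models on $\Z^d$, $d\geq3$: Bernoulli bond percolation
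above its critical density, and the Ising model below its critical
temperature. Both are treated through the Fortuin--Kasteleyn random
cluster model (the FK model); definitions are in the next section. In
either model a large droplet of one phase inside the other is close to
a multiple of the Wulff crystal
\begin{equation}\label{E:wulff}
 \W=\{x\in\R^d: x\cdot a\leq\tau(a)\text{ for all }a\in\R^d\},
\end{equation}
where the norm $\tau$ is the surface tension. Our main result is an
upper bound on the curvature of $\W$, valid throughout the coexistence
region and uniform over the surface of the crystal.

In two dimensions the Wulff construction was justified for percolation
in \cite{ACC} and for the Ising model at low temperature in \cite{DKS}.
The curvature of $\W$ is then bounded away from $0$ and $\infty$ (see
\cite{CI} for percolation), and much is known about the droplet
boundary. Alexander \cite{Al2} and Uzun and Alexander \cite{UA} gave
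upper and lower bounds with exponent $1/3$ for its local roughness, the
inward deviation from the convex hull, and Hammond \cite{Ha1},
\cite{Ha2} found the exact order of the maximum deviation. For $d\geq3$
the construction was justified by Cerf (see \cite{Ce}), Bodineau
\cite{Bo1}, and Cerf and Pisztora \cite{CP}. Those proofs require no
information on the curvature of $\W$, and give none. The convexity of
$\tau$ is equivalent to a ``simplex'' or ``pyramidal'' inequality, and
the relation of its strict form to the geometry of $\W$ is discussed in
\cite{DS} and \cite{MMR}.

In three dimensions one cannot expect the principal curvatures to be
bounded. The Ising crystal has facets at low temperature \cite{BEF}.
According to Gruber and Mullins \cite{GrM} and Pokrovsky and Talapov
\cite{PT}, at distance $x$ from the edge of a facet the surface should
lie at a depth of order $x^{3/2}$ below the facet plane. One principal
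curvature then diverges at the edge. The other vanishes, and their
product, the Gaussian curvature, is predicted to stay bounded
\cite{AAY}. For a crystal of size $n$, the exponent $3/2$ says that the
terrace one lattice unit below the facet has width of order $n^{1/3}$,
so this is where the planar exponent $1/3$ reappears. The picture is
confirmed by exact solution for dimer models, which include the
zero-temperature limit of the Ising crystal (\cite{CK}, \cite{FS},
\cite{KOS}). For general height functions with convex interactions,
Sheffield \cite{Sh} proved strict convexity of the surface tension,
without a rate. We prove the bound on Gaussian curvature in an
integrated form, up to a subpolynomial factor, for percolation and the
Ising model themselves. We deduce that the facet exponent is at least
$3/2$.

The proof needs an upper bound on the roughness of interfaces, uniform
in their orientation. At low temperature, interfaces orthogonal to an
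axis are rigid (\cite{Do}, \cite{GG}). For the Ising model with
$d\geq4$, Jiang and Lang \cite{JL} have recently shown that they undergo
no roughening transition. Laslier and Lubetzky \cite{LL} have obtained a
Gaussian free field limit for tilted Ising interfaces in $d=3$ at low
temperature. We show that the width at scale $n$ is $n^{o(1)}$ for all
orientations, all $d\geq3$ and all parameters in the coexistence region.

The link between roughness and curvature is as follows. Suppose that $d$
slopes nearly give equality in the simplex inequality. From planes with
these slopes one can build a surface covered with pyramids, whose cost
barely exceeds that of a single plane of the mean slope. If the pyramids
are taller than the width of an interface, however, each one must carry
a definite cost. Their density is a determinant formed from the slopes,
divided by a power of their height. Thus the defect in the simplex
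inequality is at least this determinant, up to a power of the width.

\section{Definitions, Preliminaries, Statement of Main Results}

Fix $d\geq3$ and put $D=d-1$. We write $|\cdot|$ for the sup norm of a
vector and the cardinality of a set, and $\|\cdot\|$ for the Euclidean
norm. Let $\Lambda_m(z)=\{x\in\Z^d:|x-z|\leq m\}$, a \emph{box of radius
$m$}, and let $\Lambda_m=\Lambda_m(0)$. For $G\subset\Z^d$, $\partial G$
is the set of vertices of $G$ with a neighbor outside $G$.

Given a finite graph and a set of \emph{wired} vertices, the FK measure
gives to a configuration of open and closed bonds the weight
\begin{equation}\label{E:FK}
 p^{\#\{\text{open bonds}\}}(1-p)^{\#\{\text{closed bonds}\}}
 q^{\#\{\text{open clusters with no wired vertex}\}}.
\end{equation}
We write $P^1_G$ for this measure when $\partial G$ is wired, $P^0_G$
when no vertex is, and $P$ for the infinite-volume measure. Throughout,
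\[
 q\in\{1,2\}\quad\text{and}\quad p_c(q,d)<p<1.
\]
The case $q=1$ is Bernoulli percolation, and $q=2$ represents the Ising
model with $p=1-e^{-2\beta}$, $\beta>\beta_c$. The event $A\con B$ means
that an open path joins $A$ to $B$; paths never use the wiring. The set
of vertices joined to $A$ is denoted $C_A$.

Write $x=(x',x_d)$ with $x'\in\R^D$, and let
$\mathbf B_L=\Z^d\cap([-L,L]^D\times[-L^2,L^2])$. For $s\in[-1,1]^D$
split $\partial\mathbf B_L$ into the part $\partial^-$ where
$x_d\leq s\cdot x'$ and the remainder $\partial^+$, and set
\[
 F_L(s)=-\log P^1_{\mathbf B_L}(\partial^-\ncon\partial^+),\qquad
 \sigma(s)=\lim_{L\to\infty}\frac{F_L(s)}{(2L)^D}.
\]
For $q=2$, $e^{-F_L(s)}$ is the ratio of the Ising partition functions
with Dobrushin and plus boundary conditions. The limit exists, and the
surface tension is the norm $\tau$ on $\R^d$, invariant under the
lattice symmetries, for which $\tau(-s,1)=\sigma(s)$; see \cite{MMR},
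\cite{Ce}. For a unit vector $\nu$, the \emph{cap of height $h$} is
\[
 \W(\nu,h)=\{x\in\W: x\cdot\nu\geq\tau(\nu)-h\}.
\]

The letters $c,C$ denote positive constants which may change from line
to line. They depend only on $d,p,q$ and on exponents, such as
$\epsilon$ and $k$, that have been fixed. Here is our main result.

\begin{Theorem}\label{T:main}
For every $\epsilon>0$ there exists $c>0$ with the following properties.
\begin{enumerate}
\item[(i)] For all $a_1,\dots,a_d\in[-1,1]^d$,
\[
 \sum_{i=1}^d\tau(a_i)-\tau\Big(\sum_{i=1}^da_i\Big)\geq
 c\,|\det(a_1,\dots,a_d)|^{1+\epsilon}.
\]
\item[(ii)] For all unit vectors $\nu$ and all $0<h\leq1$,
\[
 \vol\W(\nu,h)\geq c\,h^{d-1+\epsilon}.
\]
\end{enumerate}
\end{Theorem}

For $d=3$ neither statement holds with $\epsilon<0$, as one sees at any
point where $\tau$ is twice differentiable. On a smooth surface a small
cap has volume about $\pi h^2/\sqrt K$, where $K$ is the Gaussian
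curvature. Thus (ii) excludes any power-law singularity of $K$.

If $\theta$ is a unit vector orthogonal to $\nu$, let
\[
 \rho_\nu(\theta,h)=\max_{x\in\W(\nu,h)}x\cdot\theta-
 \max_{x\in\W(\nu,0)}x\cdot\theta .
\]
When $\W(\nu,0)$ is a facet, this is the distance by which the crystal
extends beyond the facet within depth $h$. The Pokrovsky--Talapov
prediction is that it has order $h^{2/3}$.

\begin{Theorem}\label{T:PT}
Let $d=3$ and let $\nu$ be any unit vector. For almost every $\theta$
and every $\epsilon>0$, we have
$\rho_\nu(\theta,h)\geq h^{2/3+\epsilon}$ for all sufficiently small $h$.
\end{Theorem}

The probabilistic input is the following bound on roughness.

\begin{Theorem}\label{T:flat}
For every $k\geq1$ there exists $w_0$ such that the following holds for
$w\geq w_0$. Let $G\subset\Z^d$ have diameter at most $w^k$, let $\nu$
be a unit vector, and let $\partial G$ be partitioned into $\partial^-$
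and $\partial^+$, with $\partial^-\subset\{x:\nu\cdot x\leq a\}$. Then
\[
 P^1_G\big(\partial^-\con\{x:\nu\cdot x\geq a+w\}\ \big|\
 \partial^-\ncon\partial^+\big)\leq w^{-k}.
\]
\end{Theorem}

This also has a consequence for droplets. Call $K$ \emph{$n$-admissible}
if it is the set of lattice points of a convex subset of $[-n^2,n^2]^d$,
with $0\in K$ and $|K|\geq n^d$. Let $\mathcal D_n$ be the event that
$K\ncon\infty$ for some $n$-admissible $K$. As in the Wulff problem, the
shape is not prescribed. Following \cite{UA}, define the \emph{maximum
local roughness} of a finite set $S$ by
$\MLR(S)=\max_{x\in\partial S}\dist(x,\partial\Co(S))$, where $\Co$ is
the convex hull.

\begin{Theorem}\label{T:droplet}
Let $q=1$ and $\epsilon>0$. Under $P(\,\cdot\mid\mathcal D_n)$, with
probability tending to $1$, every $n$-admissible $K$ with
$K\ncon\infty$ satisfies $\MLR(C_K)\leq n^\epsilon$.
\end{Theorem}

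We do not remove the $\epsilon$ from Theorem \ref{T:main}, nor prove the
upper bound matching Theorem \ref{T:PT}. Theorem \ref{T:droplet} is not
proved for the droplet conditioned on its volume alone.

Most of the work goes into Theorem \ref{T:flat}. The probability of
separating two sets is a log-supermodular function of the sets. We use
this first to show that, above a small scale, the interface is a graph.
If its fluctuations were polynomially large, a rescaled limit would be a
real-valued height field with log-supermodular densities and
polynomially growing variance. Such a field is log-concave, and the
Poincar\'e inequality for log-concave measures shows that it cannot
exist in two or more horizontal dimensions.

We use freely the FKG inequality, the Markov property and the comparison
of boundary conditions for FK measures, and the fact that a bond is
closed with conditional probability at least $1-p$ given all others. We
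also need five results from the literature.

\emph{BHK inequality} (\cite{BHK}, Theorem 2.1). Consider the FK measure
with $q\geq1$ on a finite graph, conditioned on $A\ncon B$. Two functions
of the open bond clusters of $A$ and $B$, each increasing in the first
and decreasing in the second, are positively correlated.

\emph{Local uniqueness} (\cite{Pi}, Theorem 3.1, together with \cite{GM}
for $q=1$ and \cite{Bo2} for $q=2$). Let $\mathcal U(z,m)$ be the event
that the configuration in $\Lambda_{10m}(z)$ has exactly one cluster of
diameter at least $m$, and that this \emph{large cluster} crosses every
box of radius $m$ in $\Lambda_{10m}(z)$ in every direction. Under any
boundary condition on $\Lambda_{10m}(z)$,
\begin{equation}\label{E:unique}
 \mathcal U(z,m)\text{ has probability at least }1-Ce^{-cm}.
\end{equation}

\emph{Weak mixing} (\cite{DGR}, Corollary 1.4, for $q=2$; trivial for
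$q=1$). For a bond $e$ at the origin,
\begin{equation}\label{E:mix}
 P^1_{\Lambda_m}(e\text{ open})-P^0_{\Lambda_m}(e\text{ open})
 \leq Ce^{-cm}.
\end{equation}

\emph{Ahlswede--Daykin inequality} (\cite{AD}). Call $f\geq0$
\emph{log-supermodular} if $f(x)f(y)\leq f(x\vee y)f(x\wedge y)$. For
functions on $\Z^n$, this property is preserved by summing out a
coordinate.

\emph{Poincar\'e inequality} (\cite{Kl}, Theorem 1.2). A log-concave
probability measure on a Euclidean space of dimension $n\geq2$, whose
covariance has largest eigenvalue $\chi$, satisfies
\begin{equation}\label{E:KLS}
 \Var g\leq C\chi\log n\ E\|\nabla g\|^2,
\end{equation}
with $C$ universal. (The logarithm has now been removed, see
\cite{BKL}, but we do not need this.)

\section{Attractive Height Fields}

This section does not involve the FK model. Let $X=(X_x)_{x\in\Z^2}$ be
a real random field with $X_0=0$, and let $\varphi_\lambda$ be the
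centered Gaussian density of variance $\lambda^2$.

\begin{Definition}
$X$ is \emph{attractive} if for every finite $V\subset\Z^2$ and every
$\lambda>0$ the function
\[
 f_{V,\lambda}(y)=\int_\R E\prod_{x\in V}\varphi_\lambda(y_x-X_x-c)\,dc,
 \qquad y\in\R^V,
\]
is log-supermodular.
\end{Definition}

\begin{Proposition}\label{P:field}
Let $X$ be attractive and centered, with stationary increments, and
suppose its nearest neighbor increments have variance at most $1$. Then
there is no $\alpha>0$ such that $\Var X_x\geq|x|^{2\alpha}$ for all
$|x|\geq2$.
\end{Proposition}

For the rest of the section we assume that such an $\alpha$ exists. Let
$\zeta_x$ be independent $N(0,\lambda^2)$ variables, let $Y=X+\zeta$,
and let $[Y_V]$ be the restriction of $Y$ to $V$, modulo constants. Then
$f=f_{V,\lambda}$ is the density of $[Y_V]$ in the coordinates
$y_x-y_{x_0}$, for any fixed $x_0\in V$. Put $U=\log(\sup f/f)\geq0$.
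Differentiation gives
$\Hess U(y)=\lambda^{-2}I-\lambda^{-4}\Cov(\zeta\mid[Y_V]=y)$. The rows
of this matrix sum to $0$, because $U$ is invariant under adding
constants. Its off-diagonal entries are nonpositive, because $X$ is
attractive. Hence
\begin{equation}\label{E:hess}
 \Hess U(v,v)=\sum_{\{x,z\}\subset V}c_{xz}(v_x-v_z)^2,\quad
 c_{xz}=\lambda^{-4}\Cov(\zeta_x,\zeta_z\mid[Y_V])\geq0 .
\end{equation}
In particular $U$ is convex. This is the basic fact about L-convex
functions \cite{Mu}, and \eqref{E:hess} is the form of Hessian familiar
from convex gradient models. For an earlier use of the isoperimetry of
log-concave measures to bound such surfaces, see \cite{MP}.

Our aim is to show that the nearest neighbor conductances $c_{xz}$ are
rarely small. We begin with a small ball estimate. Write $\osc_T$ for
the maximum minus the minimum over $T$.

\begin{Lemma}\label{L:ball}
Let $R$ be large and let $T\subset[-R,R]^2$ have $n\geq2$ points. Suppose
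$\Var(X_x-X_z)\geq\delta^2$ for distinct $x,z\in T$. Then for all
$a\in\R^T$ and $b\geq1$,
\[
 P\big(\osc_T(X-a)\leq b\big)\leq
 \big(Cb\,\delta^{-1}(\log R)^2\big)^{n-1}.
\]
\end{Lemma}

\begin{proof}
Take $V=T$ and $\lambda=1$. The probability in question is at most
$C^nP(\osc_T(Y-a)\leq b+2)\leq C^n(2b+4)^{n-1}\sup f$, so it is enough
to bound $\sup f$. If $y^0$ minimizes $U$, convexity and integration by
parts give $EU(Y)\leq E[\nabla U(Y)\cdot(Y-y^0)]=n-1$.

Let $k=\lceil10\log R\rceil$ and let $Y^j,\widetilde Y^j$, $j\leq k$, be
independent copies of $Y$ on $T$. Let $\bar y$ be the average of these
$2k$ vectors, and put $\psi^j=(Y^j-\widetilde Y^j)/2k$. A log-concave
density on $\R$ is bounded by the reciprocal of its standard deviation.
So for $x\neq z$ we have $|\psi^j_x-\psi^j_z|\geq\delta/8k$ with
probability at least $1/2$. By a union bound and Markov's inequality we
can fix a realization in which
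\[
 \max_j|\psi^j_x-\psi^j_z|\geq\frac{\delta}{8k}\ \ (x\neq z),\quad
 \frac1k\sum_j\big(U(Y^j)+U(\widetilde Y^j)\big)\leq8n,\quad
 \sum_j\|\psi^j\|^2\leq R^5 .
\]
By convexity, $U(\bar y+\sum_j\theta_j\psi^j)\leq8n$ whenever all
$|\theta_j|\leq1$. Since $U\geq0$ and $\Hess U\leq I$, we also have
$U(\bar y+v)\leq2U(\bar y)+\|v\|^2$ for every $v$. Let
$\Gamma=(\log R)^{-1}\sum_j\gamma_j\psi^j$, with independent standard
normal $\gamma_j$. The event $\max_j|\gamma_j|>\log R$ has probability
smaller than any power of $1/R$, so $EU(\bar y+\Gamma)\leq9n$.

Put $\delta'=c\,\delta(\log R)^{-2}$. For $c$ small, every increment of
$\delta'\zeta$ has variance at most that of the corresponding increment
of $\Gamma$. We interpolate as in the Sudakov--Fernique inequality. By
Gaussian integration by parts and \eqref{E:hess}, the derivative in $t$
of $EU(\bar y+\sqrt t\,\Gamma+\sqrt{1-t}\,\delta'\zeta)$ equals
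\[
 \frac12\sum_{\{x,z\}}E[c_{xz}]
 \big(\Var(\Gamma_x-\Gamma_z)-2\delta'^2\big)\geq0 .
\]
Thus $EU(\bar y+\delta'\zeta)\leq9n$. The density of
$\bar y+\delta'\zeta$ modulo constants is at most $\delta'^{-(n-1)}$, so
Jensen's inequality gives
$1/\sup f=\int e^{-U}\geq\delta'^{\,n-1}e^{-9n}$.
\end{proof}

From now on $V=[-R,R]^2\cap\Z^2$ and $\eta=(\log R)^{-2}$.

\begin{Lemma}\label{L:posterior}
There exists $C$ such that, for $\lambda=(\log R)^C$ and $R$ large,
\[
 P\big(\Var(\zeta_x\mid[Y_V])\leq1/\eta\big)\leq\eta
 \quad\text{for all }x\in V.
\]
\end{Lemma}

\begin{proof}
Suppose this fails at $x$. For $z\in V$ put
$\widehat X_z=Y_z-E(\zeta_z\mid[Y_{V+z-x}])$, a function of $Y$ on
$V'=[-3R,3R]^2$. By stationarity and Chebyshev's inequality,
$|\widehat X_z-X_z|\leq1/\eta$ with probability at least $\eta/2$. Let
$S=V\cap\rho\Z^2$, where $\rho$ is the integer part of a large power of
$\log R$, and let $n=\lceil\eta|S|/4\rceil$. Let $\mathcal E$ be the
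event that $\osc_T(X-\widehat X)\leq2/\eta$ for some $T\subset S$ with
$n$ points. Then $P(\mathcal E)\geq\eta/4$.

If $X$ and $Y$ were independent, with the same marginal laws, Lemma
\ref{L:ball} would bound the probability of $\mathcal E$ by
\[
 (4e/\eta)^n\big(C\eta^{-2}\rho^{-\alpha}\big)^{n-1}\leq e^{-n}.
\]
The entropy inequality therefore gives $\eta n/4\leq\mathcal I+\log2$,
where $\mathcal I$ is the mutual information of $X$ and $Y$ on $V'$.

On the other hand, $2\mathcal I\leq\log\det(I+\lambda^{-2}\Sigma)$, where
$\Sigma$ is the covariance of $X$ on $V'$. Divide $V'$ into $O(R^2/\lambda)$
rectangles of side at most $\sqrt\lambda$, and let $\Pi$ be the orthogonal
projection onto functions constant on each. The determinant of a
positive definite matrix is at most the product of the determinants of
its two diagonal blocks. Since $\operatorname{tr}\Sigma\leq CR^4$ and
$\operatorname{tr}(I-\Pi)\Sigma\leq CR^2\lambda$, we obtain
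\[
 \mathcal I\leq C(\operatorname{rank}\Pi)\log R
 +\lambda^{-2}\operatorname{tr}(I-\Pi)\Sigma
 \leq C\lambda^{-1}R^2\log R .
\]
As $\eta n\geq c\eta^2R^2/\rho^2$, this is a contradiction once
$\lambda\geq\rho^2(\log R)^6$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:field}]
Take $\lambda$ from Lemma \ref{L:posterior}. Call a nearest neighbor
bond $e=\{x,z\}$ of $V$ \emph{weak} if $c_{xz}<\lambda^{-4}$. Given
$[Y_V]$, the variables $\zeta_x-\zeta_z$ and $X_z-X_x$ differ by a
constant, so
\[
 2\Cov(\zeta_x,\zeta_z\mid[Y_V])\geq
 \Var(\zeta_x\mid[Y_V])-\Var(X_x-X_z\mid[Y_V]).
\]
The last term has mean at most $1$. By Lemma \ref{L:posterior} and
Markov's inequality, each bond is weak with probability at most $3\eta$.

Give $\R^V$ modulo constants the Euclidean norm
$\|v\|_*^2=\sum_ev_e^2$, where $v_e$ is the difference of $v$ along the
bond $e$. Gradients and Laplacians will refer to this norm. Let $\chi$ be
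the largest eigenvalue of the covariance of $[Y_V]$, and choose $\theta$
with $\|\theta\|_*=1$ so that $F=\sum_e\theta_eY_e$ has variance $\chi$.
Let $\mathcal L=\Delta-\nabla U\cdot\nabla$. For smooth compactly
supported $g$, with $v=\nabla g$, Bochner's formula and \eqref{E:KLS}
give respectively
\[
 E\Hess U(v,v)\leq E(\mathcal Lg)^2,\qquad
 E\|v\|_*^2\leq C\chi\log R\ E(\mathcal Lg)^2 .
\]
Integrate by parts, separate the weak bonds from the others, and apply
Cauchy--Schwarz to each sum. This yields
\[
 -E[F\mathcal Lg]=E\sum_e\theta_ev_e\leq
 \big(\lambda^2+(C\eta\chi\log R)^{1/2}\big)
 \big(E(\mathcal Lg)^2\big)^{1/2}.
\]
The functions $\mathcal Lg$ are dense among the mean zero functions in
$L^2$ (\cite{CFM}, Lemma 3). Letting $-\mathcal Lg\to F$ gives
$\chi\leq\lambda^2\chi^{1/2}+\chi/2$ for large $R$, that is,
$\chi\leq4\lambda^4$. The effective resistance between two vertices of
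$V$ is at most $C\log R$. Hence
$\Var X_x\leq\Var(Y_x-Y_0)\leq C\lambda^4\log R$ for all $x\in V$. For
$|x|=R$ large this contradicts $\Var X_x\geq R^{2\alpha}$.
\end{proof}

\section{Sources and Coarse Graining}

On a finite graph, a \emph{source configuration} is a function $\xi$
from the vertices to $\{-2,-1,0,1,2\}$. It determines the sets
$A=\{\xi\geq1\}$ and $B=\{\xi\leq-1\}$, and the wired set $\{|\xi|=2\}$.
Let $Z(\xi)$ be the sum of the weights \eqref{E:FK} over the
configurations with $A\ncon B$, and let $P_\xi$ be the corresponding
probability measure.

\begin{Lemma}\label{L:super}
$Z$ is log-supermodular. If $\xi\leq\xi'$, then for every set $S$,
\begin{equation}\label{E:mono}
 P_\xi(S\ncon B)\leq P_{\xi'}(S\ncon B'),\qquad
 P_\xi(S\con A)\leq P_{\xi'}(S\con A').
\end{equation}
\end{Lemma}

\begin{proof}
Since $Z>0$, it is enough to consider unit changes at two vertices
$x\neq y$. Of the four source configurations involved, let $\xi$ be the
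one in which $|\xi_x|$ and $|\xi_y|$ are smallest. Moving $\xi_x$ one
step away from $0$ multiplies each weight by a factor $g_x$. For the
step from $0$ to $1$ this is the indicator of $x\ncon B$. For the step
from $1$ to $2$ it is $1$ if $x\con\{\xi=2\}$ and $1/q$ otherwise. Both
are increasing in the cluster of $A$ and decreasing in that of $B$; for
the two downward steps the reverse holds. Moving both $\xi_x$ and
$\xi_y$ gives a factor at least $g_xg_y$ if the steps have the same
direction, and at most $g_xg_y$ otherwise. The required inequality now
follows from the BHK inequality, on the graph in which $\{\xi=2\}$ and
$\{\xi=-2\}$ are each contracted to a vertex.

For the first part of \eqref{E:mono} we may assume $S\cap B=\emptyset$.
Let $\xi^S$ be $\xi$ with its zeros in $S$ raised to $1$, so that
$P_\xi(S\ncon B)=Z(\xi^S)/Z(\xi)$. Then $\xi^S\vee\xi'=(\xi')^S$ and
$Z(\xi^S\wedge\xi')\leq Z(\xi)$, which gives the claim. The second part
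is symmetric.
\end{proof}

When there is no wiring, the lemma reads
\begin{multline}\label{E:four}
 P(A\ncon B)\,P(A'\ncon B')\\
 \leq P(A\cup A'\ncon B\cap B')\,P(A\cap A'\ncon B\cup B').
\end{multline}

The next lemma lets us change distant wiring; it is trivial for $q=1$.
The argument is Alexander's method of controlling regions \cite{Al1}.
A set is \emph{$*$-connected} if it is connected by steps of sup norm
$1$.

\begin{Lemma}\label{L:decouple}
Fix $k$ and let $m$ be large. Let $G$ be a finite subgraph of $\Z^d$, or
of a quotient of $\Z^d$ in which boxes of radius $m$ embed. Let
$E,\Sigma\subset G$. Suppose that $\Sigma$ has at most $m^k$ vertices and
at most two $*$-connected components, separates $E$ from $\partial G$,
and is at sup distance at least $m$ from both. If $\phi,\phi'$ are FK
measures on $G$ with arbitrary boundary conditions, then
$\phi(\mathcal F)\leq C\phi'(\mathcal F)$ for every event $\mathcal F$
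determined by the bonds in $E$.
\end{Lemma}

\begin{proof}
Let $\omega$ be the configuration within distance $m/2$ of $\Sigma$. Its
laws under $\phi$, $\phi'$ and $\phi(\,\cdot\mid\mathcal F)$ lie
stochastically between those for free and wired conditions on the
$(m-1)$-neighborhood of $\Sigma$. By \eqref{E:mix} and monotone coupling
they are within $o(1)$ of each other in total variation. Let
$\mathcal T$ be the set of $\omega$ such that
$\phi(\omega)\leq2\phi'(\omega)$ and
$\mathcal U(z,\lfloor m/20\rfloor)$ holds for all $z\in\Sigma$. By
\eqref{E:unique}, $\phi(\mathcal T\mid\mathcal F)\geq1/2$. For
$\omega\in\mathcal T$, at most two clusters of $\omega$ join the inner
side of the shell to the outer side. The exterior can affect the
interior only by joining these two, so
$\phi(\mathcal F\mid\omega)\leq q\,\phi'(\mathcal F\mid\omega)$. Hence
$\phi(\mathcal F)\leq2\phi(\mathcal F\cap\mathcal T)
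\leq4q\,\phi'(\mathcal F)$.
\end{proof}

We now set up an interface with exact translation symmetry. Fix an
integer $k\geq2$, let $w$ be a large integer, and put
\[
 n=w^k,\qquad r=\lceil w^{1/100}\rceil,\qquad
 N=\lceil(\log r)^2\rceil,\qquad Q(y)=\Lambda_r(y).
\]
A quantity is \emph{negligible} if it is at most $\exp(-r^c)$. Let
$\ell\in\Z^d$ be primitive with $\|\ell\|\leq2n^2$, and write
$\ell(x)=\ell\cdot x$. Until Proposition \ref{P:cyl} is proved we work on
the cylinder $\Z^d/(n^5\ker\ell)$. There $P$ denotes the limit of the
free FK measures on $\{|\ell(x)|\leq j\}$. It is invariant under
translations and under $x\mapsto-x$, and \eqref{E:unique} and
\eqref{E:four} pass to the limit. For $t\in\Z$ let
\[
 A_t=\{\ell(x)\leq t\},\quad
 B_t=\{\ell(x)\geq t+\lceil w\|\ell\|\rceil\},\quad
 P_t=P(\,\cdot\mid A_t\ncon B_t).
\]
The probability $P(A_t\ncon B_t)$ does not depend on $t$. The slab
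between $A_t$ and $B_t$ has at most $w^C$ vertices, so union bounds over
it preserve negligibility. All estimates will be uniform in $\ell$.

Call a set \emph{thick} if it is a union of boxes of radius $r$, as
$A_t$ and $B_t$ are. If $A$ is thick and $m\leq r$, then
\begin{equation}\label{E:giant}
\begin{gathered}
 \text{on $\mathcal U(z,m)$, if $\Lambda_m(z)$ meets $C_A$,}\\
 \text{the large cluster of $\Lambda_{10m}(z)$ lies in $C_A$.}
\end{gathered}
\end{equation}
Indeed, a path from $\Lambda_m(z)$ to $A$ either leaves
$\Lambda_{2m}(z)$, and so meets the large cluster, or ends there. In the
second case $A\cap\Lambda_{4m}(z)$ contains a box of radius $m$, which
the large cluster meets.

The next two lemmas concern boxes of radius at most $r^2$, which we
identify with boxes in $\Z^d$. A \emph{site} is a point $i\in N\Z^d$. It
is \emph{bad} if $\mathcal U(i,N)$ fails, and it is an \emph{$A$-site}
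if $\Lambda_N(i)$ meets $C_A$. Suppose $A,B$ are thick and $A\ncon B$.
By \eqref{E:giant}, an $A$-site which is not bad is not a $B$-site, and
its $2d$ neighboring sites are $A$-sites.

\begin{Lemma}\label{L:density}
Let $A\supset A_t$ and $B\supset B_t$ be disjoint and thick. Let
$r\leq\rho\leq r^2$ and suppose $\Lambda_\rho(z)\cap A=\emptyset$. Given
$A\ncon B$, except with negligible probability,
\begin{enumerate}
\item[(i)] $\Lambda_{\rho/2}(z)$ contains at most $C\rho^{d-1}$ bad sites;
\item[(ii)] if $z\in C_A$, then $\Lambda_\rho(z)$ contains at least
$\rho^dN^{-C}$ $A$-sites.
\end{enumerate}
The same holds with $A$ and $B$ interchanged.
\end{Lemma}

\begin{proof}
Let $R_j=\Lambda_{20Nj}(z)$ and $J=\lfloor\rho/20N\rfloor-2$. Let $a_j$
and $b_j$ be the numbers of $A$-sites and bad sites in $R_j$. Among any
$m$ sites there are $cm$ whose boxes of radius $10N$ are disjoint. Since
$e^{-cN}$ is smaller than any power of $1/r$, \eqref{E:unique} and a
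union bound show that $b_j\geq m$ has probability at most $e^{-m}$,
given the bonds not in $R_{j+1}$.

For $j\leq J$ let $K$ be the set joined to $A$ by open paths avoiding
$R_{j+1}$, and let $e_j$ be the number of bonds from $K$ to $R_{j+1}$.
The event $A\ncon B$ implies $K\cap B=\emptyset$. Conversely it occurs
if $K\cap B=\emptyset$ and these $e_j$ bonds are closed. Hence, for $C$
large,
\begin{align*}
 P(A\ncon B,\ e_j=s,\ b_j\geq Cs+\sqrt r)
 &\leq e^{-Cs-\sqrt r}P(K\cap B=\emptyset,\ e_j=s)\\
 &\leq e^{-s-\sqrt r}P(A\ncon B).
\end{align*}
So we may assume $b_j\leq Ce_j+\sqrt r$ for all $j\leq J$. As
$e_J\leq C\rho^{d-1}$, this gives (i).

We also have $e_j\leq CN^d(a_{j+2}-a_j)$. A bond of $N\Z^d$ leaving the
set of $A$-sites of $R_j$ either starts at a bad site or ends at an
$A$-site of $R_{j+1}\setminus R_j$. The isoperimetric inequality yields
\[
 a_j^{1-1/d}\leq CN^d(a_{j+2}-a_j)+C\sqrt r .
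\]
If $z\in C_A$ then $a_j\geq j$, so for $j\geq J/2$ the last term can be
absorbed on the left. Then $a_{j+2}^{1/d}\geq a_j^{1/d}+cN^{-d}$, and
(ii) follows by summation.
\end{proof}

\begin{Lemma}\label{L:clean}
For every integer $a\geq0$ there is an integer $b>a$ with the following
property. Let $A\supset A_t$ be thick and disjoint from $B=B_t$, and let
$z$ be any vertex. Given $A\ncon B$, except with negligible probability,
if $z\in C_B$ then some box of radius $rN^a$ in $\Lambda_{rN^b}(z)$
misses $C_A$.
\end{Lemma}

\begin{proof}
Put $h=rN^a$ and $\rho=rN^b/10$. If $\Lambda_{4\rho}(z)$ meets $B$, the
box can be found inside $B$. Otherwise, by Lemma \ref{L:density}, we may
assume that there are at least $\rho^dN^{-C}$ $B$-sites in
$\Lambda_\rho(z)$ and at most $C\rho^{d-1}$ bad sites in
$\Lambda_{2\rho}(z)$. We may also assume that $\Lambda_{3r}(x)$ contains
at least $r^dN^{-C}$ $A$-sites for each $x\in C_A\cap\Lambda_{2\rho}(z)$.
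This follows from thickness if $Q(x)$ meets $A$, and from Lemma
\ref{L:density} if not.

Cover $\Lambda_\rho(z)$, with bounded overlap, by cells
$\Lambda_{4h}(y)\subset\Lambda_{2\rho}(z)$. Suppose every $\Lambda_h(y)$
meets $C_A$. Then in each cell the $A$-sites form a fraction at least
$N^{-C}$ of the sites. Let $S$ be the set of $B$-sites of the cell which
are not bad. It contains no $A$-site, and each site of the cell outside
$S$ and adjacent to it is bad. By the relative isoperimetric inequality
in a cube, the cell has at least $|S|/rN^C$ bad sites. So its number of
$B$-sites is at most $rN^C$ times its number of bad sites. Summing over
cells gives $\rho^d\leq rN^C\rho^{d-1}$, where $C$ depends on $a$ but
not on $b$. This is false for $b$ large.
\end{proof}

We can now exclude large overhangs. The idea of combining a clean box
with unions of translates comes from the work of Caffarelli and de la
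Llave on plane-like minimizers \cite{CL}. Under $P_t$ we abbreviate
$C_{A_t}$ and $C_{B_t}$ to $C_A$ and $C_B$.

\begin{Lemma}\label{L:direction}
There exists $u\in\Z^d$, with $|u|\leq rN^C$ and
$\ell(u)\geq r\sum_i|\ell_i|$, such that for every $t$ the following
event $\mathcal G_t$ fails with negligible $P_t$-probability. For all
vertices $y$:
\begin{enumerate}
\item[(a)] if $Q(y)$ misses $C_B$, so does $\Lambda_{2r}(y-u)$, and if
$Q(y)$ misses $C_A$, so does $\Lambda_{2r}(y+u)$;
\item[(b)] if $y\in C_B$, then $Q(y')$ misses $C_A$ for some $y'$ with
$|y'-y|\leq rN^C$;
\item[(c)] if $\Lambda_{10r}(y)$ misses $C_B$ and $Q(y)$ meets $C_A$,
then $C_A$ meets every $Q(y')\subset\Lambda_{10r}(y)$ and contains every
open path from $Q(y)$ which leaves $\Lambda_{2r}(y)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
All three statements are trivial for $y$ farther than $r^2$ from the
slab, so it suffices to treat a fixed $y$. Statement (b) is Lemma
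\ref{L:clean} with $a=0$; let $b$ be the exponent obtained there.
Conditioning on $C_B$ reveals no bond of a box which misses $C_B$. Hence
(c) follows from \eqref{E:unique} and \eqref{E:giant}.

For (a), define
\[
 \alpha(v)=\max_t\frac{P(A_t\cup Q(v)\ncon B_t\cup Q(0))}
 {P(A_t\ncon B_t)} .
\]
Let $b'$ be the exponent given by Lemma \ref{L:clean} for $a=b+1$, and
put $\rho_1=2rN^b$, $\rho_2=2rN^{b'}$. For each
$u_i\in\rho_1\Z^d\cap\Lambda_{\rho_2}$ let $v_i$ maximize $\alpha$ over
$\Lambda_{\rho_1}(u_i)$. There are at most $N^C$ indices $i$. We claim
that $\prod_i\alpha(v_i)$ is negligible.

We may assume the product is positive. Let $t$ be the largest of the
maximizing values in the definitions of the $\alpha(v_i)$, and let
$A=A_t\cup\bigcup_iQ(v_i)$. Apply \eqref{E:four} repeatedly. At each step
its last factor is at most $P(A_{t'}\ncon B_{t'})$ for some $t'$, and so
\[
 \prod_i\alpha(v_i)\leq
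 \frac{P(A\ncon B_t\cup Q(0))}{P(A_t\ncon B_t)}
 \leq P(Q(0)\ncon A\mid A\ncon B_t).
\]
Every box of radius $rN^{b+1}$ in $\Lambda_{\rho_2}$ meets $A$. By Lemma
\ref{L:clean}, $C_{B_t}$ therefore misses $\Lambda_{2\rho_1}$, except
with negligible probability. Given such a $C_{B_t}$, we may assume
$\mathcal U(y,r)$ for all $y\in\Lambda_{\rho_1}$. One of the $v_i$ lies in
$\Lambda_{\rho_1}$, and applying \eqref{E:giant} along a path from it to
$0$ shows that $Q(0)\con A$. This proves the claim.

It follows that some $\alpha(v_i)$ is negligible. With $u=u_i$, the
function $\alpha$ is then negligible on all of $\Lambda_{\rho_1}(u)$.
Now suppose that $A_t\ncon B_t$, that $Q(y)$ misses $C_B$, and that $C_B$
meets $\Lambda_{2r}(y-u)$. Apply Lemma \ref{L:clean} with $a=0$ and
$A=A_t\cup Q(y)$. Outside an event of negligible $P_t$-probability, we
find $z$ with $|z-(y-u)|\leq\rho_1$ such that
$A_t\cup Q(y)\ncon B_t\cup Q(z)$. For each $z$ this has
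$P_t$-probability at most $\alpha(y-z)$, which is negligible. This gives
the first half of (a). The second half follows by a point reflection
exchanging $A_t$ and $B_t$.

Finally, take a configuration in $\mathcal G_t$ and a box
$Q(y)\subset A_t$. By (a), $\Lambda_{(j+1)r}(y-ju)$ misses $B_t$ for all
$j\geq0$. This forces $\ell(u)\geq r\sum_i|\ell_i|$.
\end{proof}

\section{The Width of the Interface}

We continue on the cylinder. Let $\kappa=\ell(u)$. On the event
$A_t\ncon B_t$ define
\[
 H(y)=\max\{j\in\Z: Q(y+ju)\cap C_B=\emptyset\}.
\]
Then $H(y-u)=H(y)+1$, and always
\begin{equation}\label{E:range}
 -2\leq H(y)-(t-\ell(y))/\kappa\leq w .
\end{equation}
On $\mathcal G_t$ we have, for all $y$,
\begin{gather}
 |H(y)-H(y')|\leq1\quad\text{if }|y-y'|=1,\label{E:lip}\\
 \Lambda_{10r}(y+ju)\text{ misses $C_B$, and $Q(y+ju)$ meets $C_A$,
 if }j\leq H(y)-r,\label{E:below}\\
 \Lambda_{10r}(y+ju)\text{ misses $C_A$ if }j\geq H(y)+r .\label{E:above}
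\end{gather}
Indeed, \eqref{E:lip} is immediate from (a). By iterating (a),
$\Lambda_{r^2}(y+ju)$ misses $C_B$ for $j\leq H(y)-r$. These boxes
contain the $10r$-neighborhood of a lattice path through their centers,
which ends in $A_t$. Applying (c) along this path gives \eqref{E:below}.
By (b), some box of radius $r$ within distance $rN^C$ of $y+(H(y)+1)u$
misses $C_A$, and iterating (a) gives \eqref{E:above}.

The law of $H$ under $P_{t+\kappa}$ is that of $H+1$ under $P_t$. Hence
under $\bar P=\kappa^{-1}\sum_{t=0}^{\kappa-1}P_t$ the field $H$ has
stationary increments. Write $\Delta_y=H(y)-H(0)$, and let $\mu(y)$ and
$\varsigma(y)$ be its mean and standard deviation under $\bar P$. By
\eqref{E:range}, $\varsigma(y)\leq w+2$.

The law of $H$ is approximately log-supermodular, in the following sense.

\begin{Lemma}\label{L:sandwich}
Let $(y_x)_{x\in V}$ be a finite family of vertices and let
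$2r\leq m\leq w^2$ be an integer. There is a log-supermodular function
$\Xi$ on $\Z^V$, invariant under adding constants, such that up to
negligible additive errors
\begin{multline*}
 \sum_{j\in\Z}\bar P\big(r\leq H(y_x)+j-g_x\leq m-r
 \text{ for all }x\big)\leq\Xi(g)\\
 \leq\sum_{j\in\Z}\bar P\big(0\leq H(y_x)+j-g_x\leq m+r
 \text{ for all }x\big).
\end{multline*}
\end{Lemma}

\begin{proof}
Let $S^-(g)$ be the union of the boxes $Q(y_x+ju)$ with $j\leq g_x$, and
$S^+(g)$ the union of those with $j\geq g_x+m$. Put
\[
 \mathcal E_t(g)=\{A_t\cup S^-(g)\ncon B_t\cup S^+(g)\},\qquad
 \Xi(g)=\kappa^{-1}\sum_{t\in\Z}P_t(\mathcal E_t(g)).
\]
By \eqref{E:four}, $P_t(\mathcal E_t(g))$ is log-supermodular in
$(t,g)$, so $\Xi$ is log-supermodular by the Ahlswede--Daykin inequality.
Translation by $u$ shows that $\Xi(g+1)=\Xi(g)$.

Suppose $\mathcal G_t$ occurs. If $\mathcal E_t(g)$ occurs, then
$0\leq H(y_x)-g_x\leq m+r$ by the definition of $H$ and \eqref{E:below}.
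Conversely, let $r\leq H(y_x)-g_x\leq m-r$ for all $x$. Then $S^-(g)$
misses $C_B$ and $S^+(g)$ misses $C_A$. Consider boxes $Q(z)$ of $S^-(g)$
and $Q(z')$ of $S^+(g)$. Since $Q(z)$ meets $C_A$ and $\Lambda_{10r}(z')$
does not, $|z-z'|>9r$. An open path between the two boxes would lie in
$C_A$ by (c), which is impossible. So $\mathcal E_t(g)$ occurs.

It remains to sum over $t$. At most $w^C$ values contribute to any of
the three sums: for the outer two by \eqref{E:range}, and for $\Xi$
because $\mathcal E_t(g)$ requires its two sets to be disjoint.
\end{proof}

\begin{Lemma}\label{L:tail}
For all $y$ and all $\lambda>0$, up to a negligible error,
\[
 \bar P\big(|\Delta_y-\mu(y)|\geq\lambda(\varsigma(y)+r)\big)
 \leq Ce^{-c\lambda}.
\]
\end{Lemma}

\begin{proof}
Apply Lemma \ref{L:sandwich} to the family $(0,y)$ with
$m=100\lceil\varsigma(y)+r\rceil$, and let $\pi(a)=\Xi(0,a)$. Comparing
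$g=(j,a+j)$ with $g'=(0,b)$ gives $\pi(a)\pi(b)\leq\pi(a+j)\pi(b-j)$ for
$0\leq j\leq b-a$. Thus $\pi$ is log-concave. Up to negligible errors,
\[
 \bar E\,(m-2r+1-|\Delta_y-a|)_+\leq\pi(a)\leq
 \bar E\,(m+r+1-|\Delta_y-a|)_+ .
\]
Let $a_0=\lfloor\mu(y)\rfloor$. Then $m/2\leq\pi(a_0)\leq2m$, while
$\pi(a_0\pm3m)\leq m/100$ by Chebyshev's inequality. Log-concavity gives
$\pi(a)\leq Cm\,e^{-|a-a_0|/3m}$ for all $a$. By the lower bound on
$\pi$, the event $|\Delta_y-a|\leq m/2$ has probability at most
$Ce^{-|a-a_0|/3m}$ plus a negligible term. Now sum over intervals of
length $m$ covering the range allowed by \eqref{E:range}.
\end{proof}

Call $(\ell(z)-t)/\|\ell\|$ the \emph{level} of $z$.

\begin{Proposition}\label{P:cyl}
If $w$ is large, then for every $\ell$ there exist $t$, a vertex $z$ of
level at most $w-1$, and a set $B\supset B_t$, disjoint from $A_t$ and
with $(B\setminus B_t)\cap\Lambda_n(z)=\emptyset$, such that
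\[
 P(z\con A_t\mid A_t\ncon B)<1/n .
\]
\end{Proposition}

\begin{proof}
Suppose instead that, along a sequence of pairs $(w,\ell)$ with
$w\to\infty$, this probability is at least $1/n$ for all such $t,z,B$.
By reflection we then also have $P_t(z'\con B_t)\geq1/n$ for every $z'$
of level at least $2$. Choose a coordinate $i$ with $|u_i|=|u|$, and let
$\Pi\cong\Z^2$ be spanned by two other coordinate vectors. This is where
$d\geq3$ is used. For $y\in\Pi$ and all $j$ we have $|y+ju|\geq|y|/2$.

We first show that
\begin{equation}\label{E:far}
 \varsigma(y)>w^{1/2}\quad\text{for }y\in\Pi,\ n^2\leq|y|\leq n^3 .
\end{equation}
Let $(y_1,y_2)$ be $(0,y)$ or $(y,0)$, and fix $t$. A step $u$ raises the
level by an amount between $r$ and $r^2$. Choose $z'=y_1+j'u$ with level
in $[2,2+r^2]$, and $z=y_2+ju$ with level in $[w-1-r^2,w-1]$. Let $S$ be
the union of the boxes $Q(y_1+iu)$, $i\geq j'+r$. If $z'\in C_B$, then on
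$\mathcal G_t$ we have $H(y_1)<j'$, and $S$ misses $C_A$ by
\eqref{E:above}. So $P_t(S\ncon A_t)\geq1/2n$. If a box of $S$ is not
contained in $B_t$, its center differs from $z$ in $\Z^d$ by a vector of
norm between $n^2/2$ and $n^4$. The periods of the cylinder have norm at
least $n^5$, so $S\setminus B_t$ misses $\Lambda_n(z)$. Our assumption,
with $B=B_t\cup S$, gives
\[
 P_t(z\con A_t,\ S\ncon A_t)\geq1/2n^2 .
\]
On this event and $\mathcal G_t$, \eqref{E:below} and \eqref{E:above}
give $H(y_2)-H(y_1)\geq j-j'-3r$. Hence each of the two events
$\pm(\Delta_y+\ell(y)/\kappa)\geq w/2r^2$ has $\bar P$-probability at
least $1/3n^2$. By Lemma \ref{L:tail},
$w/r^2\leq C(\varsigma(y)+r)\log n$, and \eqref{E:far} follows.

Next we choose a scale and a basis adapted to it. Let
\[
 \mathcal B(s)=\{y\in\Pi:|y|\leq n^2,\ \varsigma(y)\leq s\},\qquad
 v(s)=\max_{a,b\in\mathcal B(s)}|\det(a,b)| .
\]
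By \eqref{E:lip}, $1\leq v(s)\leq2n^4$ for $s\geq2$. Fix $K$ with
$w^{K/8}>2n^4$, and let $s$ maximize $v(s)s^{-K}$ on $[w^{1/4},w^{1/2}]$.
Then $s\leq w^{3/8}$, so $v(\lambda s)\leq\lambda^Kv(s)$ for
$1\leq\lambda\leq w^{1/8}$. Let $a,b\in\mathcal B(s)$ attain $v(s)$. For
$x=(x_1,x_2)\in\Z^2$ put
\[
 y_x=x_1a+x_2b,\qquad X^w_x=(\Delta_{y_x}-\mu(y_x))/s .
\]
The field $X^w$ is centered with stationary increments, and its nearest
neighbor increments have variance at most $1$. Fix $x$ and
$\lambda\geq1$, and suppose $\varsigma(y_x)\leq\lambda s$ with $w$ large.
By \eqref{E:far}, $y_x\in\mathcal B(\lambda s)$. Taking determinants
with $a$ and with $b$ gives $|x|v(s)\leq v(\lambda s)$, so
$|x|\leq\lambda^K$. Therefore $\liminf_w\Var X^w_x\geq|x|^{2/K}$ for
$|x|\geq2$.

Along a subsequence, the finite-dimensional laws of $X^w$ converge to
those of a field $X$. By Lemma \ref{L:tail} and \eqref{E:range} the
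fourth moments are bounded, so means and variances converge too. To see
that $X$ is attractive, fix $V$ and $\lambda$, apply Lemma
\ref{L:sandwich} with $m=\lceil\sqrt{rs}\,\rceil$, and put
\[
 f^w(\psi)=\frac1{s\,m^{|V|}}\sum_{g\in\Z^V}\Xi(g)\prod_{x\in V}
 \varphi_\lambda\Big(\psi_x-\frac{g_x-\mu(y_x)}{s}\Big),
 \qquad\psi\in\R^V .
\]
The summand is log-supermodular in $(g,\psi)$, so $f^w$ is
log-supermodular. We have $r/m\to0$ and $m/s\to0$, and the negligible
errors are multiplied by at most $(Cs)^{|V|}$. Hence both bounds in
Lemma \ref{L:sandwich} give
\[
 f^w(\psi)=\bar E\Big[\frac1s\sum_{j\in\Z}\prod_{x\in V}
 \varphi_\lambda(\psi_x-X^w_x-j/s)\Big]+o(1)
 \longrightarrow f_{V,\lambda}(\psi).
\]
So $X$ is attractive, and this contradicts Proposition \ref{P:field}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flat}]
We prove slightly more. Let $\xi$ be any source configuration on $G$
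with $|\xi|=2$ on $\partial G$ and $A\subset\{\nu\cdot x\leq a\}$. We
claim that for large integers $w$,
\begin{equation}\label{E:flat}
 P_\xi\big(A\con\{\nu\cdot x\geq a+2w\}\big)\leq w^{-k}.
\end{equation}
Since the integer $k$ is arbitrary, this implies the theorem.

Suppose \eqref{E:flat} fails. List the vertices $y\notin B$ with
$\nu\cdot y\geq a+2w$ in decreasing order of $\nu\cdot y$, and consider
the first one joined to $A$. For some $y$ in the list, the probability
that $y\con A$, given that no earlier vertex is joined to $A$, is at
least $w^{-k}/|G|$. Lower $\xi$ to $-1$ at the earlier vertices and
translate $y$ to the origin. With $n=w^{k(d+2)+1}$ we now have
\[
 A\subset\{\nu\cdot x\leq-2w\},\quad
 G\setminus B\subset\Lambda_n\cap\{\nu\cdot x\leq0\},\quad
 P_\xi(0\con A)\geq w/n .
\]
Let $\ell$ be the primitive vector in the direction of a lattice point
nearest to $n^2\nu$. Then $|\ell(x)/\|\ell\|-\nu\cdot x|\leq1/2$ on
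$\Lambda_n$. Take $t$, $z$ and a set $B'\supset B_t$ from Proposition
\ref{P:cyl}.

Place $G$ in a long finite piece of the cylinder, with the origin at $z$,
and extend $\xi$ by $-2$. As $\partial G$ is wired, the law inside $G$ is
unchanged. Let $\xi'$ equal $2$ on $\{\xi=2\}$, $1$ on the rest of $A_t$,
$-1$ on $B'$ and $0$ elsewhere. The set $A$ lies below level $-w$, and
$G\setminus B$ misses $B'$, so $\xi\leq\xi'$. By \eqref{E:mono},
$P_{\xi'}(z\con A_t)\geq w/n$. This is a ratio of the probabilities of
two events determined between levels $-1$ and $w+2$, and all the wiring
of $\xi'$ lies below level $-w$. Apply Lemma \ref{L:decouple}, with
$\Sigma$ made of two layers of unit thickness at levels $-w/2$ and
$3w/2$. We obtain $P(z\con A_t\mid A_t\ncon B')\geq cw/n$, a
contradiction.
\end{proof}

From here on $P$ is again the measure on $\Z^d$.

\begin{proof}[Proof of Theorem \ref{T:droplet}]
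Clearly $P(\mathcal D_n)\geq\exp(-Cn^d)$. Let $m=n^{d+1}$ and
$B=\partial\Lambda_m$. Apply \eqref{E:unique} at the origin at all scales
above $m/2$. Except with probability $Ce^{-cm}$, every cluster meeting
both $\Lambda_{n^2}$ and $B$ is infinite. So we may replace $\infty$ by
$B$ throughout.

Let $w=n^{\epsilon/2}$. Consider the half-spaces
$\mathcal H=\{\nu\cdot x\leq a\}$, with $\nu$ in an $m^{-2}$-net of the
sphere and $a$ an integer, $|a|\leq dm$. There are at most $n^C$ of them.
If $C_K$ has a point at distance $2w$ or more from $\Co(K)$, then for one
of them $K\subset\mathcal H$ and $K\con\{\nu\cdot x\geq a+w\}$.

Fix $\mathcal H$, and let $A^*$ be the set of vertices of
$\mathcal H\cap\Lambda_{n^2}$ not joined to $B$. The event $A^*=A$ is the
intersection of $A\ncon B$ with an increasing event of $C_B$. By the BHK
inequality and \eqref{E:flat}, for every fixed $k$ and large $n$,
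\[
 P\big(A\con\{\nu\cdot x\geq a+w\}\ \big|\ A^*=A\big)\leq n^{-k}.
\]
Sum over the sets $A$ which contain an $n$-admissible set. The
corresponding events $A^*=A$ are disjoint and imply $\mathcal D_n$. Then
sum over $\mathcal H$. Given $\mathcal D_n$, with probability tending to
$1$, each $C_K$ in question lies within $2w$ of $\Co(K)$. A vertex of
$\partial C_K$ has a neighbor outside $\Co(K)$, so it is within $2w+1$ of
$\partial\Co(C_K)$.
\end{proof}

\section{Assembling the Planes}

We first express the surface tension as the cost of a corridor. Fix
$\gamma>0$, let $L$ be large, put $b=\lfloor L^{1/8}\rfloor$, and let
$L^\gamma\leq w\leq b$. We write $\approx$ and $\lesssim$ for equality
and inequality up to $O(L^{D-1/2})$. All functions on $\R^D$ below are
$d$-Lipschitz for the sup norm. For $f\leq f'\leq f+Cb$, let
$\mathcal S(f,f')$ be the event that no open path in the column
$\{|x'|\leq L-b\}$ joins $\{x_d\leq f(x')\}$ to $\{x_d>f'(x')\}$, and put
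\[
 \Psi(f,f')=-\log P(\mathcal S(f,f')).
\]

Suppose $|f|\leq L^2/2$. A source configuration on $\mathbf B_L$ is a
\emph{corridor} for $(f,f')$ if it has the following three properties.
Off the boundary, $A=\{x_d\leq f\}$ and $B=\{x_d>f'\}$. The boundary is
wired, and is divided between $A$ and $B$ by a graph lying between $f$
and $f'$. Any other wired vertex has $x_d>f'+w$. If $\phi$ is the FK
measure with the wiring of such a corridor, then
\begin{equation}\label{E:corridor}
 -\log\phi(A\ncon B)\approx-\log\phi(\mathcal S(f,f'))
 \approx\Psi(f,f').
\end{equation}
Indeed, $A\ncon B$ implies $\mathcal S(f,f')$. It is implied by
$\mathcal S(f,f')$ together with the closure of $O(b^2L^{D-1})$ bonds
outside the column. This gives the first relation. The second is Lemma
\ref{L:decouple}, with $E$ the part of the column where
$f-d-1\leq x_d\leq f'+d+1$, and with $\Sigma$ the boundary of the
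$\lfloor w/10d\rfloor$-neighborhood of $E$. This neighborhood and its
complement are connected, so $\Sigma$ is $*$-connected \cite{Ti}.

\begin{Lemma}\label{L:plane}
If $f$ is affine with slope $s\in[-1,1]^D$ and $L^\gamma\leq h\leq Cb$,
then $\Psi(f-h,f+h)\approx\sigma(s)(2L)^D$.
\end{Lemma}

\begin{proof}
Write $\mathcal S$ and $\Psi$ for the event and its cost. We first show
$\Psi\approx F_L(s)$. By vertical translation and monotonicity in $h$ we
may assume $f(0)=0$. Then \eqref{E:corridor} gives $F_L(s)\lesssim\Psi$.

Conversely, condition $P^1_{\mathbf B_L}$ on $\partial^-\ncon\partial^+$.
By Theorem \ref{T:flat}, with probability $1-o(1)$ the set
$C_{\partial^-}$ lies below $f+h/3$. Let $m=\lfloor h/100d\rfloor$. Given
such a $C_{\partial^-}$, we may assume by \eqref{E:unique} that
$\mathcal U(z,m)$ holds whenever $z$ is above $f+h$ and
$\Lambda_{10m}(z)\subset\mathbf B_L$. The large clusters of these boxes
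are then all joined to the top of $\mathbf B_L$. So a path violating
$\mathcal S$ is joined to $\partial^+$. By symmetry it is also joined to
$\partial^-$, which is impossible. Thus $\mathcal S$ has conditional
probability $1-o(1)$, and \eqref{E:corridor} gives $\Psi\lesssim F_L(s)$.

Now compare the scales $L$ and $L^2$, with $h=b$ at both. The base of the
column at scale $L^2$ is tiled, up to a fraction $O(1/L)$, by translates
of $[-L,L]^D$. The event $\mathcal S$ at scale $L^2$ implies the
corresponding events for the tiles. By Lemma \ref{L:decouple} its
probability is at most the product of theirs, times $C$ per tile. By the
FKG inequality it is at least the product of theirs, times the
probability of closing all remaining bonds of the corridor. Hence
\[
 \big|(2L^2)^{-D}F_{L^2}(s)-(2L)^{-D}F_L(s)\big|\leq CL^{-1/2}.
\]
Summing this along $L,L^2,L^4,\dots$ gives
$F_L(s)\approx\sigma(s)(2L)^D$.
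\end{proof}

\begin{Proposition}\label{P:simplex}
Let $0<\epsilon<1/2$. Let $s_1,\dots,s_d\in[-1,1]^D$ have mean $\bar s$,
and put $v_i=s_i-\bar s$ and $\delta=|\det(v_1,\dots,v_D)|$. Then
\[
 \frac1d\sum_{i=1}^d\sigma(s_i)-\sigma(\bar s)\geq c\,\delta^{1+\epsilon}.
\]
\end{Proposition}

\begin{proof}
Shrinking the simplex toward $\bar s$ decreases the left side, so we may
assume that $\delta$ is positive and small. Take
\[
 w=\lceil\delta^{-\epsilon/D}\rceil,\qquad
 L=\lceil\delta^{-4}\rceil,\qquad R=50d^2w .
\]
For a function $f$, consider the corridor for $(f-w,f+w)$ in which only
the boundary is wired, and is divided by the graph of $f$. Let
$\Phi(f)=-\log P^1_{\mathbf B_L}(A\ncon B)$ for this corridor. Then
$\Phi(f)\approx\Psi(f-w,f+w)$, and by Lemma \ref{L:super},
\begin{equation}\label{E:sub}
 \Phi(f\vee g)+\Phi(f\wedge g)\leq\Phi(f)+\Phi(g).
\end{equation}

Consider the planes $x_d=s_i\cdot x'+Rj$, for $i\leq d$ and $j\in\Z$.
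Arranged in increasing order over each point, they form the surfaces
\[
 g_m(x')=\min\Big\{y:\sum_{i=1}^d\lfloor(y-s_i\cdot x')/R\rfloor
 \geq m\Big\},\qquad m\in\Z .
\]
Now keep only the planes with $|j|\leq L^2/4R$. This finite family can be
put in increasing order by repeatedly replacing two members by their
minimum and maximum. By \eqref{E:sub} the sum of the values of $\Phi$
does not increase. All but $O(L)$ of the resulting surfaces agree on
$[-L,L]^D$ with some $g_m$, and $\Phi\geq0$ for the others. By Lemma
\ref{L:plane}, some $g=g_m$ therefore satisfies
\begin{equation}\label{E:cheap}
 \Phi(g)\lesssim\frac{(2L)^D}{d}\sum_i\sigma(s_i).
\end{equation}

The function $g(x')-\bar s\cdot x'$ has oscillation at most $R$. Put
$y^*=(m+d-1)R/d$, and call $x^*\in\R^D$ a \emph{tip} if
$v_i\cdot x^*\equiv y^*$ modulo $R$ for $i\leq D$. Since $\sum_iv_i=0$,
the congruence then holds for $i=d$ too. One plane of each slope passes
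through the point $(x^*,\bar s\cdot x^*+y^*)$. On the \emph{cell}
\[
 \Omega(x^*)=\{x':|v_i\cdot(x'-x^*)|\leq R/4d\text{ for }i\leq D\}
\]
no other plane crosses these $d$ planes, and $g$ is the lowest of them:
\[
 g(x')=\bar s\cdot x'+y^*+\min_{i\leq d}v_i\cdot(x'-x^*).
\]
The cells are disjoint, and have diameter at most $CR/\delta$. The tips
have density $\delta/R^D$. So the number $M$ of cells contained in
$[-L/2,L/2]^D$ is at least $c\,\delta L^D/w^D$.

Let $f(x')=\bar s\cdot x'+y^*-10w$ and $\hat g=g\vee f$. Then
$\hat g=f+10w$ at the tips. By the choice of $R$, $\hat g=f$ at every
lattice point on the boundary of a cell. Since $g\wedge f$ is within $R$
of $f$, Lemma \ref{L:plane} gives
$\Phi(f)\approx\Psi(f-2R,f+2R)\lesssim\Phi(g\wedge f)$. By \eqref{E:sub},
\begin{equation}\label{E:upper}
 \Psi(\hat g-w,\hat g+w)\approx\Phi(\hat g)\lesssim\Phi(g).
\end{equation}

We next bound the left side from below. Let $\xi$ be the corridor for
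$(f-w,\hat g+w)$, with the boundary divided by $\hat g$, in which we also
wire the vertices with $x_d>f+3w$ lying over the boundaries of the $M$
cells. Applying \eqref{E:corridor} twice with this wiring,
\[
 \Psi(\hat g-w,\hat g+w)\approx\Psi(f-w,\hat g+w)
 -\log P_\xi\big(\{x_d\leq\hat g-w\}\ncon B\big).
\]
The first term on the right is at least
$\Psi(f-2R,f+2R)\approx\sigma(\bar s)(2L)^D$. For each of the $M$ cells
let $T$ be a box of radius $m'=\lfloor w/100d\rfloor$, centered at a
lattice point nearest to $(x^*,f(x^*)+8w)$. It lies in
$\{x_d\leq\hat g-w\}$. We claim that $T\ncon B$ has $P_\xi$-probability
at most $1/2$, given the same event for any collection of other cells.

The conditioning amounts to adding the other boxes to $A$. Let $G$ be the
part of $\mathbf B_L$ over our cell. By \eqref{E:mono} we may raise $\xi$
to $2$ on $G\cap\{x_d\leq f+3w\}$. All of $\partial G$ is now wired, so
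the configuration in $G$ is independent of the rest. By \eqref{E:flat},
with probability $1-o(1)$ the set $C_A\cap G$ lies below $f+4w$. Given
such a cluster, with probability $1-o(1)$ the events $\mathcal U(z,m')$
hold for all $z$ on the vertical segment from the center of $T$ up to
distance $10m'$ from the top of $G$. Then $T$ is joined to the top, which
belongs to $B$. This proves the claim, and so
\[
 \sigma(\bar s)(2L)^D+M\log2\lesssim\Psi(\hat g-w,\hat g+w).
\]
Combining this with \eqref{E:cheap} and \eqref{E:upper}, we get
\[
 \frac1d\sum_i\sigma(s_i)-\sigma(\bar s)\geq
 c\,\delta w^{-D}-CL^{-1/2}\geq c\,\delta^{1+\epsilon}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume $\epsilon<1/2$. For $t\in\W$ the function
$e_t(a)=\tau(a)-t\cdot a$ is nonnegative, convex and homogeneous. The
convex set $\{s\in[-1,1]^D:e_t(-s,1)\leq h\}$ contains a simplex with at
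least a fixed fraction of its volume. For the vertices of this simplex,
the left side in Proposition \ref{P:simplex} is at most $h$. So the set
has volume at most $Ch^{1/(1+\epsilon)}$. By symmetry the same holds on
each face of $[-1,1]^d$, and integration along rays gives
\begin{equation}\label{E:section}
 \vol\{a\in[-1,1]^d:e_t(a)\leq h\}\leq Ch^{1/(1+\epsilon)}
 \qquad(t\in\W,\ h\geq0).
\end{equation}

For (i), choose $t\in\W$ with $e_t(\sum_ia_i)=0$. The left side of (i)
equals $h=\sum_ie_t(a_i)$. The simplex with vertices $0,a_1,\dots,a_d$
lies in the set in \eqref{E:section}, and (i) follows.

For (ii) we may assume $h$ is small. Let $\mathbf C=\W(\nu,h)$ and
$t\in\W(\nu,0)$, and let $\mathbf D$ be the polar body of
$\mathbf C-\mathbf C$. Take $a\in\nu+\frac h2\mathbf D$. The function
$x\mapsto(x-t)\cdot a$ is at most $h/2$ on $\mathbf C$, and at most
$-h/2$ on the base of $\mathbf C$. By convexity it is negative on
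$\W\setminus\mathbf C$. Hence $e_t(a)\leq h$. Also $|a|\leq C$, because
$\mathbf C$ contains a ball of radius $ch$. So \eqref{E:section} gives
$h^d\vol\mathbf D\leq Ch^{1-\epsilon}$. By John's ellipsoid theorem
$\vol\mathbf C\cdot\vol\mathbf D\geq c$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:PT}]
Fix $0<\epsilon<1/3$, let $h$ be small, and put
$\omega=h^{2/3+\epsilon}$. Let $\mathbf K$ be the projection of
$\W(\nu,h)$ on the plane orthogonal to $\nu$, and let $\psi$ be its
support function; we identify directions with angles. Let $Y(\theta)$ be
the width, in the direction orthogonal to $\theta$, of the slice
$\{x\in\mathbf K:x\cdot\theta\geq\psi(\theta)-3\omega\}$. For small
$\eta>0$,
\[
 Y(\theta)\sin\eta\leq\psi(\theta+\eta)+\psi(\theta-\eta)
 -2\cos\eta\,(\psi(\theta)-3\omega).
\]
Integrating with $\eta=\sqrt\omega$ gives
$\int Y(\theta)\,d\theta\leq C\sqrt\omega$.

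Suppose $\rho_\nu(\theta,h)\leq\omega$. Let $t$ maximize $x\cdot\theta$
over $\W(\nu,0)$, put $a=\nu+(h/4\omega)\theta$, and let
\[
 \mathbf C'=\{x\in\W:(x-t)\cdot a\geq-h/2\}.
\]
This set contains a cap of height $h/4$. On the base of $\W(\nu,h)$ we
have $(x-t)\cdot a\leq-3h/4$, so $\mathbf C'\subset\W(\nu,h)$ by
convexity. Points of $\mathbf C'$ satisfy $(x-t)\cdot\theta\geq-2\omega$,
so they project into the slice. Theorem \ref{T:main}(ii) now gives
\[
 c\,h^{2+\epsilon}\leq\vol\mathbf C'\leq3h\omega\,Y(\theta).
\]
By Markov's inequality, the set of $\theta$ with
$\rho_\nu(\theta,h)\leq\omega$ has measure at most
$C\omega^{3/2}h^{-1-\epsilon}=Ch^{\epsilon/2}$. This is summable along
$h=2^{-j}$. Since $\rho_\nu(\theta,h)$ is increasing in $h$ and
$\epsilon$ is arbitrary, the Borel--Cantelli lemma completes the proof.
\end{proof}

\end{document}
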